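\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remarks}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hz}{\mathrm{H}^0}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Nbb}{\mathbb{N}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
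\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Hscr}{\mathscr{H}}
\newcommand{\Mscr}{\mathscr{M}}
\newcommand{\Xscr}{\mathscr{X}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\mfr}{\mathfrak{m}}
\newcommand{\nfr}{\mathfrak{n}}
\newcommand{\df}{\mathrm{d}f}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}

\title{Patching in arbitrary dimension and zeros of forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a patching theorem for solutions of homogeneous equations over a projective scheme of any dimension over a complete local ring. No group action is required. The reduction graph of field patching is replaced by a simplicial complex, and the gluing data are polynomial simplices in the variety of solutions. From this we derive a local--global principle: a system of forms has a global zero once its rank exceeds an explicit multiple of the number of variables that guarantees solubility of small systems over the completed residue fields. As an application, a smooth variety fibred in hypersurfaces of degree $d$ in $\Pbb^{n-1}$ over a smooth projective $p$-adic variety of dimension $m$ has a section, provided that $p \ge p_0(d,m)$ and that $n$ exceeds a polynomial in $d$ depending only on $m$. We also reduce polynomial bounds for nonsingular forms over $\kappa((x_1,\dots,x_q))$ to a Tsen--Lang condition in $q-1$ variables.
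\end{abstract}

{\em Keywords.} Patching, local--global principles, forms in many variables, $C_i$ fields, Berkovich spaces.

{\em 2020 Mathematics subject classifications (MSC).} 11E76, 14G05, 14G22, 12E30.

\tableofcontents

\section{Introduction}

\subsection{Patching}

A field is $C_i$ if each form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. The Tsen--Lang theorem \cite{Lang} provides such a bound for function fields over finite or algebraically closed fields. Its proof treats the coefficients of a solution as unknowns, and so converts one equation into a large system over the ground field.

Two natural families of fields resist this argument. The first consists of function fields of $p$-adic varieties. The Ax--Kochen theorem \cite{AK} controls $p$-adic systems of bounded size, whereas the Tsen--Lang system grows with the degree of the coefficients of the given form. The resulting set of exceptional primes therefore depends on that degree \cite{Zahidi, Pumplun1}. For quadratic forms, Leep \cite{Leep} avoided the difficulty by means of Springer's theorem on extensions of odd degree. The second family consists of the fields $\kappa((x_1,\dots,x_q))$ with $q \ge 2$, for which the system is infinite. The case $q=1$ is the theorem of Greenberg \cite{Greenberg}.

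For curves over complete discretely valued fields, {\em field patching} gives another route. Harbater, Hartmann and Krashen \cite{HH, HHK09, HHK15} cover a model of the curve by formal patches, indexed by the vertices of a graph, and glue along the edges by factoring matrices. They obtain local--global principles for homogeneous spaces and a Mayer--Vietoris sequence for torsors. The sequence was carried over to bitorsors and gerbes by Haase \cite{Haase}, and to crossed modules and complexes of tori by Nguy\~{\^e}n \cite{Linh}. Diagonal forms over $p$-adic curves are studied in \cite{Pumplun2}.

This method has two restrictions: the base is a curve, and the objects to be glued are governed by linear algebraic groups. As regards the first, Mehmeti \cite{Mehmeti1, Mehmeti2} developed patching on Berkovich curves and near certain fibres of relative curves. As regards the second, Bruneaux and Scavia \cite{BS} use comb smoothing to produce sections of rationally connected fibrations over a smooth relative curve from sections over its closed fibre. Here we give a form of patching that is subject to neither restriction.

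Our setting is the following. Let $(R,\mfr)$ be a complete Noetherian local domain with $\mfr \ne 0$.
\begin{itemize}
\item $\Xscr$ is a normal integral projective $R$-scheme dominating $\Spec R$. We write $m+1$ for its Krull dimension and $F$ for its function field.
\item $D \subset \Xscr$ is an effective Cartier divisor whose support contains the closed fibre, and $U := \Xscr \setminus D$.
\item $\Ecal$ is a vector bundle of rank $c \ge 1$ on $\Xscr$, and $f$ is a form of degree $d \ge 2$ in $n$ variables with coefficients in $\Hz(\Xscr,\Ecal)$. Locally, $f$ is a system of $c$ forms. Its zero scheme in $\Pbb^{n-1}_U$ is denoted by $Z$.
\end{itemize}
Semiglobal fields are obtained when $R$ is a discrete valuation ring and $m=1$. The choice $\Xscr = \Spec \kappa[[x_1,\dots,x_{m+1}]]$ gives power series fields.

\subsection{Organization of the manuscript}

Section \ref{sec:Patching} contains the patching theorem. We cover $D$ by affine open sets. A patching datum consists of a solution of $f=0$ on each formal patch, a rational curve of solutions on each double overlap, a rational triangle of solutions on each triple overlap, and so on. Theorem \ref{thm:Patching} says that if these simplices are {\em free}, then $Z \to U$ has a section. In the proof, high powers of the sections defining the covering are substituted for the coordinates of the simplices. This plays the part of a partition of unity.

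In Section \ref{sec:LocalGlobal} we construct patching data from pointwise information. Let $\Mscr$ be the Berkovich generic fibre of the completion of $\Xscr$ along $D$, and put
\[
r := c\,(m+1)!\,(8d)^{(m+1)^2}.
\]
Suppose that $d!$ is invertible on $U$ and that, over each completed residue field of $\Mscr$, any $r$ forms of degree at most $d$ in more than $u$ variables have a nontrivial common zero. Our main result, Theorem \ref{thm:LocalGlobal}, is the implication
\[
\rk(f_y) > 2(m+1)u \ \text{ for all } y \in U \quad \Longrightarrow \quad Z \to U \text{ has a section}.
\]
Here $\rk$ is the codimension of the singular locus. Since $D$ may be enlarged, the theorem applies to every nonsingular form over $F$ in enough variables, whatever its bad fibres.

Section \ref{sec:Applications} gives applications. We first express the local condition through the residue fields of the points of $D$ (Theorem \ref{thm:Residue}). We then prove an Ax--Kochen theorem over $p$-adic varieties of every dimension (Theorem \ref{thm:padic}): fibrations with smooth total space have a section once $n$ exceeds a polynomial in $d$ and $p$ is large. The exceptional primes depend neither on the base variety nor on the degree of the coefficients. Power series fields are treated in Theorem \ref{thm:PowerSeries}.

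We do not prove that $\mathbb{C}((x_1,\dots,x_q))$ is $C_q$, nor an Ax--Kochen theorem for all forms over $p$-adic function fields. Forms with a large singular locus lie outside our method, and our exponents are larger than the conjectural ones.

Several ingredients come from elsewhere. The overall plan imitates the Oka principle \cite{Gromov}. Enlarging a family of solutions by solving polar equations is Brauer's method \cite{Brauer}, and the restriction to a diagonal in Lemma \ref{lemm:Regular} is Birch's \cite{Birch}. Density of model functions is a standard tool of non-archimedean geometry (see {\em e.g.} \cite{BFJ}). For the geometry of maps from projective spaces to smooth hypersurfaces, see \cite{Mishra} and the references given there.

\subsection{Notations and conventions}

We keep the above setting throughout, and we put
\[
\nu := (m+1)^2, \qquad e := 2\nu .
\]

{\bf Rank.} Let $E$ be a field, $H$ a finite-dimensional $E$-vector space, and $g$ a form of positive degree in $n$ variables with coefficients in $H$. Its {\em rank} $\rk(g)$ is the minimum, over the nonzero linear forms $\phi$ on $H \otimes_E \bar{E}$, of the codimension in $\Abb^n_{\bar{E}}$ of the common zero set of the partial derivatives of $\phi(g)$. The empty set has infinite codimension, and an empty minimum is infinite. Thus a form of degree one has rank $\infty$ if its coefficients span $H$, and rank $0$ otherwise. For $y \in U$, we write $f_y$ for the induced form over the residue field $\kappa(y)$.

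{\bf Tsen--Lang conditions.} We denote by $u_E(r,d) \in \Nbb \cup \{\infty\}$ the least $u$ such that any $r$ forms over $E$, of positive degrees at most $d$ and in more than $u$ variables, have a nontrivial common zero. Note that $u_E(r,d) \ge r$. We say that $E$ is $C_i'$ if forms of degrees $d_1,\dots,d_r$ in more than $\sum_j d_j^i$ variables always have a nontrivial common zero. Finite fields are $C'_1$, and an extension of transcendence degree $j$ of a $C'_i$ field is $C'_{i+j}$ \cite[Chapter 5]{Pfister}.

{\bf Completions.} For a vector bundle $\Wcal$ on $\Xscr$, we let $\widehat{\Wcal} := \varprojlim_M \Wcal/\Wcal(-MD)$, a sheaf on $D$, and $\widehat{\Wcal}(*D) := \bigcup_{h \ge 0} \widehat{\Wcal(hD)}$. Tensor products of bundles are written by juxtaposition. A {\em model} is the normalized blow-up $\Xscr'$ of $\Xscr$ along a closed subscheme supported in $D$, together with the pullback $D'$ of $D$. As $R$ is excellent, $(\Xscr',D')$ again satisfies our assumptions, with the same $U$ and $m$.

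{\bf Valuations.} We use two standard facts about a Noetherian local domain $A$ which is not a field. It is dominated by a discrete valuation ring of its fraction field. For any valuation of the fraction field dominating $A$, the rational rank of the value group plus the residual transcendence degree is at most $\dim A$ (Abhyankar's inequality \cite{Abhyankar}).

\section{Patching along a divisor} \label{sec:Patching}

\subsection{Simplicial solutions}

Let $\Lcal$ be an ample line bundle on $\Xscr$ and $(g_s)_{s \in S}$ a finite family of global sections of $\Lcal$. For $\varnothing \ne \tau \subseteq S$, consider the affine open subset
\[
V_\tau := \{ z \in D : g_s(z) \neq 0 \text{ for all } s \in \tau \}
\]
of $D$. We call the family {\em admissible} if the sets $V_{\{s\}}$ cover $D$ and $V_\tau = \varnothing$ whenever $|\tau| > \nu$. Fix an admissible family and indeterminates $(\lambda_s)_{s \in S}$. For a vector bundle $\Wcal$ and $k \ge 1$, put
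\[
\Wcal[\lambda]_k := \bigoplus_{\gamma \in \Nbb^S,\ |\gamma| = k} \widehat{\Wcal}(V_{\supp \gamma})\, \lambda^\gamma ,
\]
and define $\Wcal(*D)[\lambda]_k$ in the same way. Restricting coefficients to intersections gives associative and commutative products $\Wcal[\lambda]_k \times \Wcal'[\lambda]_{k'} \to (\Wcal\Wcal')[\lambda]_{k+k'}$.

\begin{defn} \label{defn:Solution}
A {\em simplicial solution} is an element $\sigma = \sum_\gamma \sigma_\gamma \lambda^\gamma$ of $\Ocal(*D)[\lambda]_e^{\,n}$ with $f(\sigma)=0$. Equivalently, for each $\tau$, the ordinary polynomial
\[
\sigma_\tau := \sum_{\supp \gamma \subseteq \tau} \sigma_\gamma|_{V_\tau}\, \lambda^\gamma
\]
satisfies $f(\sigma_\tau)=0$. We say that $\sigma$ is {\em free} if, for each $\tau$, the $n$ sections $\partial_i f(\sigma_\tau)$ generate over $V_\tau$ the sheaf of $\widehat{\Ocal}(*D)$-modules
\[
\widehat{\Ecal}(*D) \otimes_{\Zbb} \Zbb[\lambda_s : s \in \tau]_{(d-1)e}.
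\]
\end{defn}

\begin{remk}
For $\tau=\{s\}$, freeness says that $\sigma_\tau$ is a smooth point of $Z$ over the formal patch at $V_{\{s\}}$. For $\tau = \{s,s'\}$, the polynomial $\sigma_\tau$ is a rational curve joining two such points over the overlap. It takes the place of the group element carried by an edge in field patching.
\end{remk}

\subsection{The patching theorem}

\begin{thm} \label{thm:Patching}
If some admissible family carries a free simplicial solution, then $Z \to U$ has a section along which it is smooth.
\end{thm}

Let $\sigma$ be a free simplicial solution. Choose $\Fcal = \Ocal(h_0D)$ with $\sigma \in \Fcal[\lambda]_e^{\,n}$, and put $\Gcal := \Ecal\Fcal^{d}$. We write $\df_\sigma(\eta) := \sum_i \partial_i f(\sigma)\eta_i$. We first solve the linearized equation, with a loss along $D$ that does not depend on twisting.

\begin{lemm} \label{lemm:Linear}
There is an integer $h \ge 0$ such that, for every line bundle $\Ncal$ on $\Xscr$,
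\[
(\Gcal\Ncal(-hD))[\lambda]_{de-\nu} \subseteq \df_\sigma\big((\Fcal\Ncal)[\lambda]_\nu^{\,n}\big).
\]
\end{lemm}
\begin{proof}
Note that $de-\nu = (d-1)e+\nu$. By freeness, there is an $h_1$ such that $\Ocal(-h_1D)$ annihilates the cokernel of each of the maps of coherent sheaves
\[
\df_{\sigma_\tau} : \widehat{\Fcal}^{\,n} \to \widehat{\Gcal} \otimes \Zbb[\lambda_s : s\in\tau]_{(d-1)e} \qquad \text{over } V_\tau .
\]
This stays true after twisting by any line bundle.

We prove the following by descending induction on $|\tau|$. If $|\gamma| = de-\nu$, $\supp\gamma=\tau$, and $z$ is a section over $V_\tau$ of the completion of $\Gcal\Ncal(-(\nu+1-|\tau|)h_1D)$, then $z\lambda^\gamma$ lies in the right-hand side of the lemma. The lemma then holds with $h = \nu h_1$.

For $|\tau|>\nu$ there is nothing to prove. Otherwise write $\gamma = \gamma'+\beta$ with $|\gamma'|=\nu$ and $\supp\gamma'=\tau$. Since $V_\tau$ is affine, we have $z\lambda^\beta = \df_{\sigma_\tau}(w)$ for an $n$-tuple $w$ of sections over $V_\tau$ of the completion of $\Fcal\Ncal(-(\nu-|\tau|)h_1D)$. The difference $\df_\sigma(w\lambda^{\gamma'}) - z\lambda^\gamma$ involves only monomials whose support strictly contains $\tau$. Its coefficients lie in the completion of $\Gcal\Ncal(-(\nu-|\tau|)h_1D)$. The induction hypothesis applies to each of its terms.
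\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Patching}]
Take $h$ as in Lemma \ref{lemm:Linear}. Since $D$ contains the closed fibre, there is an $a>h$ with $\Ocal(-(a-h)D) \subseteq \mfr\Ocal$. Put $\Gcal' := \Gcal(-(a+h)D)$. For an integer $N$, to be taken large, consider the finite $R$-modules
\[
M_1 := \Hz(\Xscr, \Fcal\Lcal^{Ne}(-aD))^n, \qquad M_2 := \Hz(\Xscr,\Gcal'\Lcal^{Nde}).
\]
By Serre's theorems, for large $N$ the module $M_2$ generates $\Gcal'\Lcal^{Nde}$, and
\begin{equation} \label{eq:Small}
\Hz(\Xscr,\Gcal\Lcal^{Nde}(-2aD)) \subseteq \Hz(\Xscr,\mfr\Gcal'\Lcal^{Nde}) = \mfr M_2 .
\end{equation}

{\em Step 1: substitution.} Let $\eta = \sum \eta_\gamma\lambda^\gamma \in \Wcal[\lambda]_k$. The open set $\{g^\gamma \neq 0\}$ of $\Xscr$ is affine. Hence $\eta_\gamma$ is congruent modulo $2aD$ to a section $\tilde\eta_\gamma$ of $\Wcal$ over this set. For large $N$, the sum
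\[
\eta^{[N]} := \sum_\gamma g^{N\gamma}\tilde\eta_\gamma
\]
is a global section of $\Wcal\Lcal^{Nk}$. If a section over $\{g^\gamma \ne 0\}$ vanishes on $2aD$, then for large $N$ its product with $g^{N\gamma}$ is a global section vanishing on $2aD$. Therefore any finite list of polynomial identities between elements $\eta$ holds between the $\eta^{[N]}$ modulo $2aD$, for all large $N$.

In particular, $X := \sigma^{[N]} \in \Hz(\Xscr,\Fcal\Lcal^{Ne})^n$ satisfies $f(X) \in \mfr M_2$, by \eqref{eq:Small}.

{\em Step 2: the differential.} We claim that, for large $N$,
\begin{equation} \label{eq:Surjective}
M_2 \subseteq \df_X(M_1) + \mfr M_2 .
\end{equation}
Every nonempty closed subset of $\Xscr$ meets $D$, so the $g_s$ have no common zero on $\Xscr$. Hence $\bigoplus_{k \ge 0} \Hz(\Xscr,\Gcal'\Lcal^k)$ is generated over $R[g_s : s\in S]$ by finitely many elements $z_j$, of degrees $k_j$. It suffices to treat the elements $g^\Gamma z_j$ with $|\Gamma| = Nde-k_j$.

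Choose $b_0$ such that $\prod_{s\in\tau} g_s^{b_0}$ vanishes on $aD$ whenever $|\tau|>\nu$. If more than $\nu$ entries of $\Gamma$ are at least $b_0$, then $g^\Gamma z_j \in \mfr M_2$ by \eqref{eq:Small}. In the opposite case,
\[
\sum_{s} \lfloor \Gamma_s/N \rfloor \ \ge\ de-\nu-\frac{k_j+|S|b_0}{N}.
\]
For large $N$ the left-hand side, being an integer, is at least $de-\nu$. So $\Gamma \ge N\gamma$ entrywise for some $\gamma$ with $|\gamma|=de-\nu$. Lemma \ref{lemm:Linear}, with $\Ncal = \Lcal^{k_j}(-aD)$, gives
\[
z_j\lambda^\gamma = \df_\sigma(\eta), \qquad \eta \in (\Fcal\Lcal^{k_j}(-aD))[\lambda]_\nu^{\,n}.
\]
The pairs $(j,\gamma)$ range over a finite set that does not depend on $N$. By Step 1, we thus have $g^{N\gamma}z_j \equiv \df_X(\eta^{[N]})$ modulo $2aD$ for large $N$. Multiply by $g^{\Gamma-N\gamma}$, which has degree $N\nu-k_j$. As $e=2\nu$, the vector $g^{\Gamma-N\gamma}\eta^{[N]}$ belongs to $M_1$, and \eqref{eq:Surjective} follows from \eqref{eq:Small}.

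{\em Step 3: approximation.} Fix a large $N$. For $Y \in M_1$ and $Y' \in \mfr^jM_1$, we have
\[
f(X+Y+Y') - f(X+Y) - \df_X(Y') \in \mfr^{j+1}M_2 .
\]
This follows from \eqref{eq:Small}, because each term of the expansion has at least two factors among the entries of $Y$ and $Y'$, one of them from $Y'$. If $f(X+Y) \in \mfr^jM_2$, then \eqref{eq:Surjective} provides $Y' \in \mfr^jM_1$ with $f(X+Y+Y') \in \mfr^{j+1}M_2$. Start with $Y=0$ and $j=1$. Since $R$ is complete, we obtain in the limit $X^* \in X+M_1$ with $f(X^*)=0$.

By \eqref{eq:Small} again, $\df_{X^*}-\df_X$ maps $M_1$ into $\mfr M_2$. So \eqref{eq:Surjective} holds for $X^*$, and Nakayama's lemma gives $M_2 \subseteq \df_{X^*}(M_1)$. Hence the Jacobian matrix of $f$ at $X^*$ has rank $c$ at every point of $U$. As $d \ge 2$, the vector $X^*$ vanishes nowhere on $U$, and it defines the required section.
\end{proof}

\section{The local--global principle} \label{sec:LocalGlobal}

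\subsection{The space of absolute values}

A point $x$ of $\Mscr$ consists of a point $y \in U$, called its {\em support}, and a non-archimedean absolute value on $\kappa(y)$, subject to three conditions. The absolute value is at most $1$ on $R$. Its centre on $\Xscr$ lies in $D$. A local equation of $D$ at the centre has absolute value $1/2$. We denote the completion of $\kappa(y)$ by $\Hscr(x)$.

As in \cite{Berkovich}, we give $\Mscr$ the coarsest topology making the support map continuous, and making $x \mapsto |a(x)|$ continuous on its domain for each regular function $a$ on an open subset of $U$. The space $\Mscr$ is the same for all models.

For $V$ open in $D'$, let $\tube{V}$ be the set of points whose centre on $\Xscr'$ lies in $V$. Every point of $D'$ is the centre of a point of $\Mscr$, namely of a discrete valuation of $F$. Call $V$ {\em small} if $V = D' \cap \Spec B$, where $\Spec B$ is open in $\Xscr'$ and $D'$ is defined on it by one element $t$. In that case $\tube{V}$ is the space of multiplicative seminorms on $B$ which are bounded by $1$ and satisfy $|t|=1/2$. It is compact by Tychonoff's theorem. Hence $\Mscr$ is quasi-compact. It is Hausdorff, because any two points of $U$ lie in a common affine open set.

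For $K \subseteq \Mscr$ compact, an element of $F$ that is regular at the supports of all points of $K$ defines a bounded function $x \mapsto a(x) \in \Hscr(x)$ on $K$. Let $\Acal(K)$ be the ring of uniform limits of such functions. It is a Banach ring for the supremum norm. Its elements have continuous absolute value, and those without zeros are invertible.

\begin{lemm} \label{lemm:Functions}
Let $V$ be an open subset of $D'$.
\begin{enumerate}[(i)]
\item If $V$ is small and $\widehat B$ is the $t$-adic completion of $B$, then every prime ideal of $\widehat{B}[1/t]$ is the kernel of evaluation at some point of $\tube{V}$.
\item A section of $\widehat{\Ocal}(*D')$ over $V$ is determined by its values on $\tube{V}$. Every element of $\Acal(\tube{V})$ comes from such a section.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\mathfrak{p}$ be a prime of $\widehat B$ with $t \notin \mathfrak{p}$. A maximal ideal containing $\mathfrak{p}$ contains $t$. Choose a discrete valuation dominating the corresponding localization of $\widehat B/\mathfrak{p}$. It gives a $t$-adically continuous seminorm with kernel $\mathfrak{p}$, which is determined by its restriction to $B$. This proves (i).

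For (ii) we may assume that $V$ is small. The proof of (i) also applies to $B' := (1+tB)^{-1}B$. So an element of $F$ that is regular at all supports of points of $\tube{V}$ lies in $B'[1/t]$. If its absolute value is at most $2^{-M}$ on $\tube{V}$, then it lies in $t^MB'$. Indeed, $B'$ is normal, and each minimal prime of $t$ defines a point of $\tube{V}$. Both assertions follow, since $\widehat B$ is also the completion of $B'$.
\end{proof}

The next result supplies the analogue of the bipartite reduction graph. Its nerve is contained in the barycentric subdivision of a complex of dimension at most $m$.

\begin{prop} \label{prop:Cover}
Let $(O_j)_{j \in \Sigma}$ be a finite open covering of $\Mscr$. There are a model $\Xscr'$ and an open covering $(W_I)$ of $D'$, indexed by the subsets $I \subseteq \Sigma$ with $1 \le |I| \le m+1$, such that
\begin{enumerate}[(i)]
\item $\tube{W_I} \subseteq \bigcap_{j \in I} O_j$;
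\item $W_I \cap W_J = \varnothing$ unless $I \subseteq J$ or $J \subseteq I$.
\end{enumerate}
Moreover, there is an admissible family $(g_{I,a})_{I,\ 0 \le a \le m}$ on $\Xscr'$ such that $g_{I,a}$ vanishes on $D' \setminus W_I$.
\end{prop}
\begin{proof}
For a coherent ideal $\afr$ on $\Xscr$ which is trivial on $U$, let $v_\afr(x)$ be the minimum of $-\log_2|a(x)|$, for $a$ in the stalk of $\afr$ at the centre of $x$. This function is continuous on each member of a finite covering of $\Mscr$ by compact sets $\tube{V}$, so it is continuous.

Let $\Pcal$ be the set of positive rational multiples of differences $v_\afr-v_\bfr$. We have $v_{\afr\bfr}=v_\afr+v_\bfr$, $v_{\afr+\bfr}=\min(v_\afr,v_\bfr)$ and $v_{\Ocal(-D)}=1$. So $\Pcal$ is a $\Qbb$-vector space which contains $1$ and is stable under minima. It also separates points. Indeed, two distinct points have their centres in one affine open subset of $\Xscr$, and their absolute values differ on some regular function $a$ on it. Extend the ideal $(a)$ coherently to $\Xscr$ and add $\Ocal(-MD)$ with $M$ large. By the lattice form of the Stone--Weierstrass theorem, $\Pcal$ is dense among the continuous real functions on $\Mscr$.

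Choose $\psi_j \in \Pcal$ with $\psi_j<0$ outside $O_j$ and $\max_j\psi_j>2$. Choose real numbers $\theta_j \in (0,1)$ which, together with $1$, are linearly independent over $\Qbb$. Put $\mu := \max_j(\psi_j+\theta_j)$. At a point with support $y$, the values of the $\psi_j$ and the number $1$ lie in the $\Qbb$-span of $\log_2|\kappa(y)^\times|$. By Abhyankar's inequality this span has dimension at most $m+1$. Therefore at most $m+1$ indices attain the maximum at any point. By compactness, there is an $\varepsilon \in (0,1)$ such that at most $m+1$ of the functions
\[
\chi_j := \max(0,\ \psi_j+\theta_j-\mu+\varepsilon)
\]
are positive at any point. At least one is positive, and $\chi_j$ vanishes outside $O_j$. The open sets
\[
\Omega_I := \Big\{ \min_{j\in I}\chi_j > 0 \ \text{ and } \ \min_{j\in I}\chi_j > \chi_{j'} \text{ for all } j' \notin I \Big\}
\]
cover $\Mscr$. We have $\Omega_I \subseteq \bigcap_{j\in I}O_j$, and $\Omega_I \cap \Omega_J=\varnothing$ when $I$ and $J$ are incomparable.

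Choose $\psi_I \in \Pcal$ with $\psi_I<0$ outside $\Omega_I$ and $\max_I \psi_I>0$. Write $\psi_I$ as a positive multiple of $v_{\afr_I}-v_{\bfr_I}$. Take a model on which all the ideals $\afr_I+\bfr_I$ become invertible. Let $W_I \subseteq D'$ be the open set where $\bfr_I$ generates that ideal. Then $\tube{W_I}=\{\psi_I\ge0\}$. Since every point of $D'$ is a centre, the $W_I$ cover $D'$ and satisfy (i) and (ii).

Finally, fix an ample line bundle on $\Xscr'$ and put $T_0 := D'$. Given a closed set $T_a$, prime avoidance provides, for each $I$, a section $g_{I,a}$ of a positive power of this bundle which vanishes on $D'\setminus W_I$ but at no generic point of $T_a$ lying in $W_I$. Let $T_{a+1}$ be the common zero set in $T_a$ of these sections. Then $\dim T_a \le m-a$, so $T_{m+1}=\varnothing$. Raise the sections to powers so that they have a common degree. A chain of subsets $I$ has at most $m+1$ members, so at most $\nu$ of the sections are nonzero at a given point of $D'$.
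\end{proof}

\subsection{Filling cells over a field}

In this subsection, $E$ is an infinite field in which $d!$ is invertible, and $f$ is a form of degree $d$ in $n$ variables with coefficients in an $E$-vector space $H$ of dimension $c$. Let $\mathbf{f}$ be the symmetric multilinear map with $\mathbf{f}(Y,\dots,Y)=f(Y)$. Exponents in its arguments indicate repetition. Put
\[
b := c\,8^\nu d^{\nu-1}, \qquad r := d\,(m+1)!\,b = c\,(m+1)!\,(8d)^\nu .
\]
If $P$ is a polynomial ring over $E$ in at most $\nu$ variables and $0 \le k \le d$, then
\begin{equation} \label{eq:b}
\dim (H\otimes P_{ke}) \le c\binom{2\nu d+\nu-1}{\nu-1} \le c\,d^{\nu-1}\binom{3\nu-1}{\nu-1} \le b .
\end{equation}

\begin{defn}
Let $\rho \ge 1$. An element $\sigma \in P_e^{\,n}$ is {\em $\rho$-regular} if, for $0\le k\le d-1$, the form $Y \mapsto \mathbf{f}(\sigma^k,Y^{d-k})$, which has coefficients in $H\otimes P_{ke}$, has rank at least $\rho$.
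\end{defn}

For $k=d-1$, the condition says that the $\partial_if(\sigma)$ span $H\otimes P_{(d-1)e}$. If $P$ has no variables, then $\sigma=0$, and regularity means $\rk(f)\ge\rho$. Regularity is a Zariski open condition, defined over $\Zbb[1/d!]$, on the coefficients of $f$ and $\sigma$. Indeed, dimension is upper semicontinuous in families of cones, and the linear form $\phi$ in the definition of rank ranges over a projective space.

\begin{lemm} \label{lemm:Regular}
Let $P'$ be a polynomial ring in at most $\nu$ variables, obtained from $P$ by adjoining variables, and let $\nfr$ be the ideal generated by the new variables. Let $\sigma\in P_e^{\,n}$ be $\rho$-regular and let $1 \le \rho' \le \rho$. Then the set of $\xi$ for which $\sigma+\xi$ is not $\rho'$-regular has codimension at least $\rho-\rho'-b+2$ in the affine space $\Xi := \nfr_e^{\,n}$.
\end{lemm}
\begin{proof}
We may assume that $E$ is algebraically closed. Fix $k \le d-1$ and a nonzero linear form $\phi$ on $H\otimes P'_{ke}$. Let $\mathbf{e}_1,\dots,\mathbf{e}_n$ be the standard basis, and put
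\[
G_i(\xi,Y) := \phi\big(\mathbf{f}((\sigma+\xi)^k,Y^{d-k-1},\mathbf{e}_i)\big).
\]
We claim that the common zero set of the $G_i$ has codimension at least $\rho$ in $\Xi\times\Abb^n$.

We have $P'_{ke}=\sum_{j=0}^k P_{(k-j)e}\,(\nfr_e)^j$. Let $j$ be the largest index such that $\phi$ does not vanish on $H\otimes P_{(k-j)e}(\nfr_e)^j$. Then $G_i$ is the sum of the homogeneous polynomial
\[
G_i^+(\xi,Y) := \binom{k}{j}\,\phi\big(\mathbf{f}(\sigma^{k-j},\xi^j,Y^{d-k-1},\mathbf{e}_i)\big)
\]
and of terms of lower total degree. So it is enough to prove the claim for the $G_i^+$.

As $j!$ is invertible, $(\nfr_e)^j$ is spanned by $j$-th powers. Choose $w\in\nfr_e$ such that $\phi' := \phi(w^j\,\cdot\,)$ is nonzero on $H\otimes P_{(k-j)e}$. On the linear subspace $\{\xi=wY\}\cong\Abb^n$, the $G_i^+$ are, up to a nonzero constant, the partial derivatives of $\phi'(\mathbf{f}(\sigma^{k-j},Y^{d-k+j}))$. If this form is linear, some $G_i^+$ is a nonzero constant. Otherwise the zero set of the $G_i^+$ is a cone, and it meets the subspace in codimension at least $\rho$. Each of its components contains the origin, so each has codimension at least $\rho$. The claim follows.

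Now let $\phi$ vary in its projective space. By \eqref{eq:b}, the set of triples $([\phi],\xi,Y)$ at which all $G_i$ vanish has dimension at most $b-1+\dim\Xi+n-\rho$. If $\sigma+\xi$ fails the $k$-th condition of $\rho'$-regularity, the fibre of this set over $\xi$ has dimension at least $n-\rho'+1$. This gives the stated bound.
\end{proof}

Let $I$ be a set with $1\le|I|\le m+1$. Let $\Lambda_I$ be the quotient of
\[
\Zbb[\lambda_{J,a} : \varnothing\ne J\subseteq I,\ 0\le a\le m]
\]
by the products $\lambda_{J,a}\lambda_{J',a'}$ with $J$ and $J'$ incomparable. Let $\partial\Lambda_I$ be the subring generated by the variables with $J\neq I$. Each chain of subsets defines a polynomial quotient ring in at most $\nu$ variables, by setting the variables outside the chain equal to zero. An element is zero if and only if its restrictions to all maximal chains are zero.

Fix an integer $u \ge r$, and put $\rho_l := 2(m+1-l)u+1$ for $0 \le l \le m+1$.

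\begin{defn}
An {\em $I$-cell} over $E$ is an element $\sigma\in(\Lambda_I\otimes E)_e^{\,n}$ with $f(\sigma)=0$, whose restriction to each maximal chain is $\rho_{|I|}$-regular. An {\em $I$-boundary} is an element $\sigma\in(\partial\Lambda_I\otimes E)_e^{\,n}$ with $f(\sigma)=0$, whose restriction to each maximal chain of proper nonempty subsets is $\rho_{|I|-1}$-regular.
\end{defn}

When $|I|=1$, the only candidate for a boundary is $0$, and it is one exactly when $\rk(f)\ge\rho_0$.

\begin{prop} \label{prop:Filling}
Assume that $u_E(r,d)\le u$. Let $\sigma$ be an $I$-boundary, and let $\nfr$ be the ideal of $\Lambda_I\otimes E$ generated by the variables $\lambda_{I,a}$. Then there is a $\xi_0\in\nfr_e^{\,n}$ such that $\sigma+\xi_0$ is an $I$-cell. Moreover, the map
\[
\nfr_e^{\,n}\to H\otimes\nfr_{de},\qquad \xi\mapsto f(\sigma+\xi)
\]
has surjective differential at $\xi_0$.
\end{prop}
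\begin{proof}
Apply Lemma \ref{lemm:Regular} to each maximal chain, with $\rho=\rho_{|I|-1}$ and $\rho'=\rho_{|I|}$. Restriction to a chain maps $\nfr_e^{\,n}$ linearly onto the space $\Xi$ of that lemma. Hence the set of $\xi$ for which regularity fails on some chain has codimension at least $2u-b+2\ge u+2$. The closure of the cone over this set has codimension at least $u+1$. We also have $\dim\nfr_e^{\,n}\ge n\ge\rk(f)>u$. As $E$ is infinite, some linear subspace $L$ of dimension $u+1$, defined over $E$, meets that closed cone at most in the origin.

We have
\[
f(\sigma+\xi)=\sum_{j=1}^d\binom{d}{j}\mathbf{f}(\sigma^{d-j},\xi^j).
\]
There are at most $(m+1)!$ maximal chains. By \eqref{eq:b}, the vanishing of all $d$ summands therefore amounts to at most $r$ homogeneous equations in $\xi$, of positive degrees at most $d$. They have a nonzero solution $\xi_0\in L$, and $\sigma' := \sigma+\xi_0$ is a cell.

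For the differential we argue as in Lemma \ref{lemm:Linear}. Let $z\in H$, and let $\lambda^\gamma\in\nfr_{de}$ be a nonzero monomial with support $\tau$. Write $\gamma=\gamma'+\beta$ with $|\gamma'|=e$ and $\supp\gamma'=\tau$. By regularity, there is a $w\in E^n$ such that $\df_{\sigma'}(w)$ becomes $z\lambda^\beta$ when the variables outside $\tau$ are set to zero. Then $w\lambda^{\gamma'}\in\nfr_e^{\,n}$, and $\df_{\sigma'}(w\lambda^{\gamma'})-z\lambda^\gamma$ involves only monomials of strictly larger support. We conclude by descending induction on $|\tau|$.
\end{proof}

\subsection{From local to global}

We return to the general setting and prove the main result.

\begin{thm} \label{thm:LocalGlobal}
Assume that $d!$ is invertible on $U$, and let $r = c\,(m+1)!\,(8d)^{(m+1)^2}$. Let $u$ be an integer such that
\begin{enumerate}[(i)]
\item $u_{\Hscr(x)}(r,d)\le u$ for every $x\in\Mscr$;
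\item $\rk(f_y)>2(m+1)u$ for every $y\in U$.
\end{enumerate}
Then $Z\to U$ has a section along which it is smooth. In particular, $f$ has a nonsingular zero over $F$.
\end{thm}

For $K\subseteq\Mscr$ compact, an {\em $I$-cell over $K$} is an element of $(\Lambda_I\otimes\Acal(K))_e^{\,n}$ whose value at each $x\in K$ is an $I$-cell over $\Hscr(x)$. Boundaries over $K$ are defined likewise. A cell {\em fills} a boundary if setting the variables $\lambda_{I,a}$ to zero turns it into that boundary.

\begin{lemm} \label{lemm:LocalFilling}
Under the hypotheses of Theorem \ref{thm:LocalGlobal}, let $\sigma$ be an $I$-boundary over $K$ and let $x\in K$. Then $\sigma$ is filled by a cell over some compact neighbourhood of $x$ in $K$.
\end{lemm}
\begin{proof}
Shrink $K$ so that $\Ecal$ is trivial on an open set containing all its supports. The equation $f(\sigma+\xi)=0$ becomes a polynomial system $\Phi(\xi)=0$ over $\Acal(K)$. Proposition \ref{prop:Filling} gives a solution $\xi_0$ over $\Hscr(x)$ which defines a cell. It also gives a minor $\Delta$ of the Jacobian matrix, of size equal to the number of equations, that does not vanish at $(x,\xi_0)$.

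Let $C>1$ be larger than the norms of the coefficients of $\Phi$, than $|\xi_0|$, and than $|\Delta(x,\xi_0)|^{-1}$. Let $\varepsilon>0$. The local ring of $U$ at the support of $x$ has dense image in $\Hscr(x)$. So we can choose $\xi_1$ with entries in this ring, and then shrink $K$ around $x$, in such a way that $|\xi_1(x)-\xi_0|\le\varepsilon$ and
\[
|\xi_1|\le C,\qquad |\Delta(\xi_1)|\ge C^{-1},\qquad |\Phi(\xi_1)|\le\varepsilon \qquad\text{on } K.
\]
For small $\varepsilon$, Newton's method in the variables of the minor $\Delta$ converges in the Banach ring $\Acal(K)$. It yields a solution $\xi$, and $|\xi-\xi_1|$ tends to $0$ with $\varepsilon$. Regularity is Zariski open. Hence, for small $\varepsilon$, the element $\sigma+\xi$ is a cell at $x$, and then also on a neighbourhood of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LocalGlobal}]
We first build finite sets $\Ccal_1,\dots,\Ccal_{m+1}$. A member of $\Ccal_l$ will be a $\{1,\dots,l\}$-cell over a compact set, called its domain. We transport cells between totally ordered sets of equal size by the increasing bijection.

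Suppose that $\Ccal_1,\dots,\Ccal_{l-1}$ are built, and put $I=\{1,\dots,l\}$. A {\em configuration} $\omega$ is a choice of $\sigma^J\in\Ccal_{|J|}$ for each proper nonempty $J\subset I$, subject to the following condition on the intersection $K_\omega$ of their domains: for $J'\subset J$, each monomial of $\Lambda_{J'}$ has the same coefficient in $\sigma^J$ as in $\sigma^{J'}$. The cells of a configuration assemble into an $I$-boundary over $K_\omega$. For $l=1$ there is a single configuration, with $K_\omega=\Mscr$, and it gives a boundary by hypothesis (ii).

There are finitely many configurations. For each one, Lemma \ref{lemm:LocalFilling} and compactness give finitely many cells filling its boundary, over compact sets $K_{\omega,i}\subseteq K_\omega$ whose relative interiors cover $K_\omega$. Let $\Ccal_l$ be the set of all these cells.

For a fixed $\omega$, the unions of $\Mscr\setminus K_\omega$ with the relative interiors of the $K_{\omega,i}$ form an open covering of $\Mscr$. (We ignore the $\omega$ with $K_\omega$ empty.) Let $(O_j)_{j\in\Sigma}$ be a finite open covering that refines all of these coverings, for all $l \le m+1$. Order $\Sigma$ totally, and put $O_I:=\bigcap_{j\in I}O_j$.

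To each $I\subseteq\Sigma$ with $1\le|I|\le m+1$ and $O_I\neq\varnothing$, we attach a cell $\sigma^I\in\Ccal_{|I|}$ whose domain contains $O_I$ and which fills the configuration $(\sigma^J)_{\varnothing \ne J\subsetneq I}$. This is done by induction on $|I|$. The cells already chosen form a configuration $\omega$ with $O_I\subseteq K_\omega$. By the choice of the covering, $O_I$ then lies in a single $K_{\omega,i}$, and we take the corresponding cell.

Now apply Proposition \ref{prop:Cover} to $(O_j)$. We get a model $\Xscr'$ and an admissible family $(g_s)$, indexed by pairs $s=(I,a)$. If $V_\tau\ne\varnothing$, then the subsets occurring in $\tau$ form a chain, and its largest member $I(\tau)$ satisfies $\tube{V_\tau}\subseteq O_{I(\tau)}$. For $|\gamma|=e$ with such a support $\tau$, let $\sigma_\gamma$ be the coefficient of $\lambda^\gamma$ in $\sigma^{I(\tau)}$. By Lemma \ref{lemm:Functions}(ii), it is an $n$-tuple of sections of $\widehat{\Ocal}(*D')$ over $V_\tau$. Put $\sigma:=\sum_\gamma\sigma_\gamma\lambda^\gamma$.

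As the cells are compatible, $\sigma_\tau$ is obtained from $\sigma^{I(\tau)}$ by setting the variables outside $\tau$ to zero. So $f(\sigma_\tau)$ vanishes on $\tube{V_\tau}$, and it is zero by Lemma \ref{lemm:Functions}(ii). By regularity of $\sigma^{I(\tau)}$, the $\partial_if(\sigma_\tau)$ span, at each point of $\tube{V_\tau}$, the whole space of $\Ecal$-valued forms of degree $(d-1)e$ in the variables of $\tau$. Lemma \ref{lemm:Functions}(i) and Nakayama's lemma show that they generate the sheaf of Definition \ref{defn:Solution}. Thus $\sigma$ is a free simplicial solution on $\Xscr'$, and Theorem \ref{thm:Patching} completes the proof.
\end{proof}

\section{Applications} \label{sec:Applications}

\subsection{From residue fields to the function field}

The local condition of Theorem \ref{thm:LocalGlobal} can be deduced from a condition on the residue fields of $D$. We use two classical theorems.
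\begin{itemize}
\item (Ax--Kochen--Ershov \cite{AK, Ershov}.) Henselian valued fields of residue characteristic $0$ with elementarily equivalent residue fields and value groups are elementarily equivalent. By taking ultraproducts, one gets the following. For each first-order sentence there is a $p_0$ such that two henselian valued fields agree on the sentence whenever they have the same value group and the same residue field, of characteristic $0$ or at least $p_0$.
\item (Brauer \cite{Brauer}.) Suppose that, for each $j\le d$, all diagonal forms of degree $j$ in more than $N$ variables over $E$ have a nontrivial zero. Then $u_E(r,d)$ is bounded in terms of $r$, $d$ and $N$ alone.
\end{itemize}
Put $A_m := 2(m+1)\,(m+1)!\,8^{(m+1)^2}$, and let $p \ge 0$ be the residue characteristic of $R$.

\begin{thm} \label{thm:Residue}
Let $s\ge0$ be an integer. There are constants $p_0$ and $\rho$, depending only on $c$, $d$, $m$ and $s$, with the following property. Assume that $\kappa(z)$ is $C'_{s+\dim\overline{\{z\}}}$ for every $z\in D$. Then $Z\to U$ has a section in each of these cases:
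\begin{enumerate}[(i)]
\item $p=0$ or $p\ge p_0$, and $\rk(f_y)>A_m\,c\,d^{\,s+(m+1)(m+2)}$ for all $y\in U$;
\item $p>d$, and $\rk(f_y)>\rho$ for all $y\in U$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $x\in\Mscr$ have centre $z$. Let $k$ and $\Gamma$ be the residue field and the value group of $\Hscr(x)$, and let $\beta$ be the rational rank of $\Gamma$. Abhyankar's inequality gives
\[
\operatorname{trdeg}(k/\kappa(z))+\beta\le m+1-\dim\overline{\{z\}} .
\]
Hence $k$ is $C'_{s+m+1-\beta}$.

(i) The fraction field of the group algebra $k[\Gamma]$ has a valuation with residue field $k$ and value group $\Gamma$. Its henselization $E$ has transcendence degree $\beta$ over $k$, so it is $C'_{s+m+1}$. Therefore $u_E(r,d)\le u:=rd^{s+m+1}$. This inequality is a first-order sentence that depends only on $c$, $d$, $m$ and $s$. For a suitable $p_0>d$, it therefore holds in every $\Hscr(x)$. Since $2(m+1)u=A_m\,c\,d^{s+(m+1)(m+2)}$, Theorem \ref{thm:LocalGlobal} applies.

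(ii) Consider a diagonal form of degree $j\le d$ in more than $j^{s+m+1}$ variables over $\Hscr(x)$, with nonzero coefficients. As $|\Gamma/j\Gamma|\le j^\beta$, more than $j^{s+m+1-\beta}$ of the coefficients have values in one class modulo $j\Gamma$. After rescaling, they give a subform with unit coefficients. Its reduction has a nontrivial zero over $k$, which lifts because $p>j$. Brauer's theorem now bounds $u_{\Hscr(x)}(r,d)$ in terms of $c$, $d$, $m$ and $s$, and Theorem \ref{thm:LocalGlobal} applies again.
\end{proof}

\subsection{Fibrations over \texorpdfstring{$p$}{p}-adic varieties}

\begin{thm} \label{thm:padic}
For all $c\ge1$, $d\ge2$ and $m \ge 1$, there are constants $p_0$ and $n_0$ with the following property. Let $k$ be a finite extension of $\Qbb_p$, let $X$ be a smooth projective integral $k$-variety of dimension $m$, and let $\Ecal$ be a vector bundle of rank $c$ on $X$. Let $Z\subset X\times\Pbb^{n-1}$ be the zero scheme of a section of $\Ecal\boxtimes\Ocal(d)$, and assume that $Z$ is smooth over $k$ of codimension $c$. If either
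\begin{enumerate}[(i)]
\item $p\ge p_0$ and $n>A_m\,c\,d^{\,m^2+3m+3}+m+c$, or
\item $p>d$ and $n\ge n_0$,
\end{enumerate}
then the projection $Z\to X$ has a section defined over $k$.
\end{thm}
\begin{proof}
Let $R$ be the ring of integers of $k$. A twist of $\Ecal$ by a very ample bundle is globally generated, and so defines a map from $X$ to a Grassmannian. Normalizing the closure of its graph, we obtain a normal projective $R$-model $\Xscr$ of $X$ to which $\Ecal$ extends as a vector bundle. After multiplication by a power of $p$, the equation $f$ of $Z$ extends as well. Let $D$ be the closed fibre, so that $U=X$. For $z\in D$, the field $\kappa(z)$ has transcendence degree $\dim\overline{\{z\}}$ over a finite field. The hypothesis of Theorem \ref{thm:Residue} thus holds with $s=1$.

It remains to show that $\rk(f_y)\ge n-m-c$ at each geometric point $y$ of $X$. Trivialize $\Ecal$ near $y$, and choose \'etale coordinates $t_1,\dots,t_m$ there. Let $\phi\neq0$, and let $C \subseteq \Abb^n$ be the cone on which the partial derivatives of $\phi(f_y)$ vanish. Cut $C$ by the $c$ equations $f_y=0$ and the $m$ equations $\phi(\partial f/\partial t_j)_y=0$. A nonzero point of the intersection would be a singular point of $Z$. Hence $\dim C\le m+c$.
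\end{proof}

\begin{coro}
Let $c=1$, and let $p$ and $n$ satisfy (i) or (ii) of Theorem \ref{thm:padic}. For $h\ge0$, consider the affine space of forms of degree $d$ in $n$ variables whose coefficients are polynomials of degree at most $h$ in $t_1,\dots,t_m$. It has a dense Zariski open subset, defined over $\Qbb$, all of whose points over a finite extension $k$ of $\Qbb_p$ have a nontrivial zero over $k(t_1,\dots,t_m)$.
\end{coro}
\begin{proof}
Take $X=\Pbb^m$ and $\Ecal=\Ocal(h)$. By Bertini's theorem, smoothness of $Z$ is a nonempty open condition.
\end{proof}

The bounds on $p$ and $n$ here are independent of $h$ and $k$. In \cite{Zahidi, Pumplun1}, all forms are allowed and $n>d^{m+2}$ suffices, but the bound on $p$ depends on $h$.

\subsection{Power series fields}

Let $\kappa$ be a field of characteristic $0$, and let $K_q$ be the fraction field of $\kappa[[x_1,\dots,x_q]]$.

\begin{thm} \label{thm:PowerSeries}
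Let $q\ge1$, and assume that $K_{q-1}$ is $C'_s$. Then every nonsingular form of degree $d\ge2$ over $K_q$ in more than $A_{q-1}\,d^{\,s+q(q+1)}$ variables has a nontrivial zero.
\end{thm}
\begin{proof}
Take $R=\kappa[[x_1,\dots,x_q]]$ and $\Xscr=\Spec R$, so that $m=q-1$. We may assume that the form $f$ has coefficients in $R$. Let $\Delta\ne0$ be its discriminant and $D$ the divisor of $x_1\Delta$. Then $\rk(f_y)=n$ for all $y\in U$.

A system with no nontrivial zero over $K_j$ has none over $K_j((x_{j+1}))$, which contains $K_{j+1}$. So $K_j$ is $C'_s$ for all $j<q$. By Noether normalization for complete local rings, the residue field of a point of $D$ is finite over one of these fields. Theorem \ref{thm:Residue}(i) now gives the result.
\end{proof}

\begin{remk}
A hypothesis of this kind on $K_{q-1}$ is necessary. Suppose that all nonsingular forms of degree $d$ over $K_q$ in more than $Ad^j$ variables have a nontrivial zero, for every $d \ge 2$. Let $f$ be a form over $K_{q-1}$, of degree $d$ in $n$ variables $T_i$, without nontrivial zeros. Then $f+x_q\sum_iT_i^d$ is nonsingular and has no nontrivial zero over $K_q$. Hence $n\le Ad^j$. Substituting $f$ into itself repeatedly, in disjoint sets of variables, gives $n^l\le Ad^{jl}$ for all $l$. Therefore $n\le d^j$, that is, $K_{q-1}$ is $C_j$. To run an induction on $q$, one would still have to pass from nonsingular forms to arbitrary systems over the same field. We leave this open.
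\end{remk}

\end{document}
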